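\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm,booktabs,natbib}
\allowdisplaybreaks
\newtheorem{condition}{Condition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\I}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\normm}[1]{\lVert#1\rVert}

\title{Optimal Rates of Convergence in Irregular Nonlinear Panel Data Models with Correlated Random Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how fast common parameters and average effects can be estimated in short nonlinear panels when the information bound is zero. The likelihood may be static or dynamic, and the law of the unit-specific coefficients may depend on the regressors in any measurable way. First, one modulus of continuity limits the accuracy of every estimator and confidence interval. A three-step procedure with no bandwidth attains this limit, up to a logarithmic factor in the sample size, for every regressor distribution. Second, in analytic models with finitely many outcomes and bounded coefficients, point identification implies a polynomial rate: the optimal rate is $n^{-\rho}$ up to logarithms, with $\rho$ rational. For a common parameter, $\rho<1/2$ whenever functional differencing yields no moment restriction. Third, we solve the two leading nonlinear versions of the model of \cite{GP}, with a random intercept and a random slope. In the logit, the exact minimax rate for the common parameter is $n^{-K/(2K+T-1)}$ with $K=\binom{T}{\lfloor T/2\rfloor}-1$, except that it is $(n\log n)^{-1/3}$ at $T=3$. In the Poisson model with $T\ge3$, it is $n^{-1/2}\exp\{\Theta((\log n)^{1/T}(\log\log n)^{1-1/T})\}$.
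\end{abstract}

\section{Introduction}
This paper determines the best attainable rate of convergence in short nonlinear panels with correlated random coefficients. The outcome history $Y_i=(Y_{i1},\dots,Y_{iT})'$ of unit $i$ has conditional density
\begin{equation}\label{eq:model}
f(y\mid X_i,\beta_i;\delta),
\end{equation}
where $f$ is known, $X_i$ collects the regressor history and any initial conditions, $\beta_i$ is a unit-specific $p\times1$ vector, and $\delta$ is a common $q\times1$ vector. The number of periods is fixed, and the law of $\beta_i$ given $X_i$ may vary arbitrarily with $X_i$. The target is $\psi=\E[m(X_i,\beta_i;\delta)]$ for a known function $m$. This covers average partial effects, mean coefficients and the coordinates of $\delta$.

The regular case is well understood. One finds moment restrictions that are free of $\beta_i$, and an information bound measures the best $\sqrt n$ accuracy \citep{C92,Bonhomme}. Such restrictions often fail to exist, and the information is then zero \citep{C10}. Zero information does not reveal whether the attainable rate is $n^{-0.49}$, $n^{-1/3}$ or $1/\log n$, and it suggests no estimator.

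\cite{GP} show how to proceed in the linear model with $T=p$. Units whose regressor matrix is nearly singular, the stayers, identify the time effects, and trimming on the determinant gives a rate approaching $n^{-1/3}$. \cite{SU} and \cite{CJR} use local polynomials to improve on this when conditional means are smooth, and the latter show how the rate depends on the density of the determinant near zero. These arguments rest on the determinant and the adjugate. They leave open what happens in nonlinear and dynamic models, where neither is available.

We give an answer in three parts. The first is a replacement for the information bound. Let $\omega(t)$ be the largest change in $\psi$ that moves the distribution of the data by a squared Hellinger distance of order $t$. Theorem~\ref{thm:main} shows that the optimal accuracy lies between the orders $\omega(1/n)$ and $\omega(\log n/n)+\sqrt{\log n/n}$. The upper bound is achieved by a procedure that solves convex programs unit by unit. It estimates no conditional probability, and it need not be told the regressor distribution or which units play the role of stayers.

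The second part says which rates can occur. For analytic models with finitely many outcomes, such as static or dynamic logit, probit, ordered and multinomial models with bounded random coefficients, Theorem~\ref{thm:power} shows that a point-identified target has optimal rate $n^{-\rho}$ up to logarithms, with $\rho$ positive and rational. Although these models are mixtures with an infinite-dimensional nuisance parameter, the logarithmic rates familiar from deconvolution never arise. Conversely, the absence of exact moment restrictions for $\delta$ always costs a power of $n$.

The third part computes the rate for $\delta$ when each unit has its own intercept and its own slope on a continuous regressor (Theorems~\ref{thm:logit} and~\ref{thm:poisson}, and Table~\ref{tab:rates}). In the linear model a third period restores the parametric rate. In the logit no finite number of periods does, but the exponent approaches $1/2$ exponentially fast. The reason is that a near-stayer has many possible outcome paths with almost the same sufficient statistic. Differencing across these paths removes the slope to very high order, with no smoothness assumption on the heterogeneity. In the Poisson model the loss relative to $n^{-1/2}$ exceeds every power of $\log n$ and is smaller than every power of $n$, so Theorem~\ref{thm:power} needs the outcome set to be finite.

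\begin{table}[ht]
\centering\small
\caption{Rates for $\delta$ with a random intercept and a random slope}\label{tab:rates}
\begin{tabular}{lccccc}
\toprule
Model & $T=2$ & $T=3$ & $T=4$ & $T=5$ & $T=6$\\
\midrule
Linear (Graham--Powell; Chamberlain) & $n^{-1/3}$ & $n^{-1/2}$ & $n^{-1/2}$ & $n^{-1/2}$ & $n^{-1/2}$\\
Logit (Theorem~\ref{thm:logit}) & $n^{-1/3}$ & $(n\log n)^{-1/3}$ & $n^{-5/13}$ & $n^{-9/22}$ & $n^{-19/43}$\\
Poisson (Theorem~\ref{thm:poisson}) & & \multicolumn{4}{c}{$n^{-1/2}\exp\{\Theta((\log n)^{1/T}(\log\log n)^{1-1/T})\}$}\\
\bottomrule
\end{tabular}
\end{table}

\textbf{Literature review.} \cite{HK} and \cite{KT} study slow rates in particular irregular models. \cite{Esc} relates irregular identification to a generalized Fisher information. For general panel models, \cite{BLM} characterize identified sets and give valid tests when the observables have finite support, \cite{PW} compute outer bounds on average effects unit by unit, and \cite{BDPW} approximate average effects by inverting the mixture operator. \cite{DHW} study exact differencing in logit models with general fixed effects. To our knowledge, no earlier work gives matching upper and lower bounds for the class (\ref{eq:model}), the power law, or the logit and Poisson rates.

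Theorem~\ref{thm:main} builds on tests between convex sets \citep{LeCam,Birge} and on the modulus of continuity of \cite{DL}. Its closest antecedents are \cite{CL} and \cite{JN}, who estimate linear functionals over finite unions of convex sets in Gaussian and other known observation schemes. Our max--min aggregation is that of \cite{JN}, and our bounded substitute for the likelihood ratio is in the spirit of \cite{Baraud}. What we add at this stage is the treatment of an unknown regressor distribution, a separate mixing law at each regressor value, and general outcome spaces. Theorem~\ref{thm:power} uses the subanalytic geometry of \cite{CM11,CM13}; \cite{BSV} prove a general result on suprema related to our Lemma~\ref{lem:exponent}.

\textbf{Organization.} Section~\ref{sec:model} describes the model and the modulus. Section~\ref{sec:est} constructs the estimator, and Section~\ref{sec:theory} states the general results. Section~\ref{sec:app} treats the logit and Poisson models. The appendices contain all proofs.

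\textbf{Notation.} $\E_n$ is the sample mean, $\normm{\cdot}$ the Euclidean norm and $\I[\cdot]$ an indicator. The $T$-vector of ones is $\iota$, and $M=I_T-\iota\iota'/T$. For an outcome path, $|y|=\iota'y$. Positive constants $c,C$ may change from line to line, and $\lesssim$, $\asymp$ denote inequality and equality up to such constants.

\section{Irregular Nonlinear Panel Data Model}\label{sec:model}
\subsection{Setup}
The pairs $(Y_i,X_i)$, $i\le n$, are i.i.d.\ with values in Euclidean Borel sets $\cY$ and $\mathcal X$. The law of $X_i$ is $G$, and (\ref{eq:model}) is a density with respect to a $\sigma$-finite measure $\nu$. The coefficient $\beta_i$ lies in a closed set $\cB\subset\R^p$, and its conditional law $\pi(\cdot\mid x)$ belongs to a given set $\Pi$ of probability measures on $\cB$. A \emph{structure} is a pair $S=(\delta,\pi)$, where $\delta\in\cD\subset\R^q$ and $x\mapsto\pi(\cdot\mid x)\in\Pi$ is measurable. Put
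\[
P_S(y\mid x)=\int f(y\mid x,b;\delta)\,\pi(db\mid x),\qquad
\tau_S(x)=\int m(x,b;\delta)\,\pi(db\mid x),\qquad
\psi(S)=\E\,\tau_S(X_i).
\]

\begin{condition}\label{c:reg}\leavevmode
\begin{enumerate}
\item $\cD$ is compact, and $\Pi$ is convex and weakly compact.
\item $f$ and $m$ are Borel, $f>0$ and $|m|\le1$. For each $(x,\delta)$, the maps $b\mapsto f(\cdot\mid x,b;\delta)\in L^1(\nu)$ and $b\mapsto m(x,b;\delta)$ are continuous.
\item $\normm{f(\cdot\mid x,b;\delta)-f(\cdot\mid x,b;\tilde\delta)}_{L^1}+|m(x,b;\delta)-m(x,b;\tilde\delta)|\le C_0\normm{\delta-\tilde\delta}$ for all arguments.
\end{enumerate}
\end{condition}

\noindent
The leading choice of $\Pi$ is the set of all laws on a compact $\cB$, which corresponds to the bounded coefficients of \cite{CJR}. The set of laws on $\R^p$ with $\int\normm{b}\,d\pi\le C$ also qualifies. Any bounded $m$ can be rescaled so that $|m|\le1$. No continuity in $x$ is required.

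\subsection{Irregularity and the Modulus of Continuity}
For densities $P,\tilde P$ let $\chi(P,\tilde P)=\int(P-\tilde P)^2/(P+\tilde P)\,d\nu$. This function is jointly convex and takes values in $[0,2]$. It satisfies $H^2\le\chi\le2H^2$, where $H^2=\int(P^{1/2}-\tilde P^{1/2})^2d\nu$. Fix a nonempty $\cD_0\subset\cD$ and define
\begin{align}
\cI(S,S_0)&=\E\,\chi\big(P_S(\cdot\mid X_i),P_{S_0}(\cdot\mid X_i)\big),\notag\\
\omega(t)&=\sup\big\{|\psi(S)-\psi(S_0)|:\ \cI(S,S_0)\le t,\ \delta_0\in\cD_0\big\},\label{eq:omega}
\end{align}
where the supremum is over structures $S$ and $S_0=(\delta_0,\pi_0)$. The choice $\cD_0=\cD$ gives minimax statements, and a singleton $\cD_0$ gives statements at one value of the common parameter. The equality $\omega(0)=0$ says that $\psi$ is point identified at every structure with $\delta_0\in\cD_0$.

The two-period linear model illustrates the definition. There $Y_{i2}-Y_{i1}$ equals $\delta+\beta_{i2}d_i$ plus noise, where $d_i$ is the change in the regressor. Raising $\delta$ by $\epsilon$ can be offset by lowering the slope by $\epsilon/d_i$, and bounded slopes permit this when $|d_i|\gtrsim\epsilon$. The other units have probability of order $\epsilon$, and each contributes at most of order $\epsilon^2$ to $\cI$. The resulting distance $\epsilon^3$ accounts for the rate $n^{-1/3}$.

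\section{Estimation}\label{sec:est}
Let $\cD_n\subset\cD$ be a grid of $O(n^q)$ points that comes within $1/(C_0n)$ of every point of $\cD$. Let $\mathcal R_n$ be the set of powers of two in $[1,n]$, and put
\[
t_n=n^{-1}\log\big(n\,|\cD_n|^2\,|\mathcal R_n|\big)\asymp n^{-1}\log n .
\]

\noindent\textbf{Step 1: the least favourable pair for each unit.}
For each $(\delta,\tilde\delta,r)\in\cD_n^2\times\mathcal R_n$ and each regressor value $x$, solve
\begin{equation}\label{eq:program}
\Psi(x)=\max_{\pi,\tilde\pi\in\Pi}\Big\{\tau-\tilde\tau-\frac r2\,\chi(P,\tilde P)\Big\}.
\end{equation}
Here $(P,\tau)$ is the integral of $(f(\cdot\mid x,b;\delta),m(x,b;\delta))$ against $\pi$, and $(\tilde P,\tilde\tau)$ is defined likewise from $(\tilde\delta,\tilde\pi)$. The objective is concave and continuous on $\Pi^2$ and Borel in $x$. A Borel maximizer therefore exists \citep[Theorem 18.19]{AB}, and we fix one.

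\medskip\noindent\textbf{Step 2: a bounding function.}
At the maximizer, set
\begin{equation}\label{eq:phi}
g=\frac{P-\tilde P}{P+\tilde P},\qquad
\phi_{\delta,\tilde\delta,r}(y,x)=\tau+r\,g(y,x)-r\int\big(g-\tfrac12g^2\big)P\,d\nu .
\end{equation}
If the true parameter is $\delta$, this function overestimates $\E[m\mid X_i]$ on average, whatever the heterogeneity. If the true parameter is $\tilde\delta$, it overestimates by at most $\Psi(X_i)$. The multiplier $r$ trades bias against noise.

\medskip\noindent\textbf{Step 3: the interval and the estimate.}
Define
\begin{equation}\label{eq:U}
\hat U=\max_{\delta\in\cD_n}\ \min_{\tilde\delta\in\cD_n,\ r\in\mathcal R_n}\big\{\E_n\phi_{\delta,\tilde\delta,r}(Y_i,X_i)+3rt_n\big\}+\sqrt{2t_n}.
\end{equation}
Let $-\hat L$ be the same statistic computed for $-m$, and let $\hat\psi=(\hat L+\hat U)/2$. The procedure uses neither $G$ nor $\cD_0$, and (\ref{eq:program}) is needed only at the observed $X_i$.

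\section{Asymptotic Theory}\label{sec:theory}
\subsection{Main result}

\begin{theorem}\label{thm:main}
Suppose Condition~\ref{c:reg} holds. Let $G$ be arbitrary and $n\ge55$.
\begin{enumerate}
\item[(i)] Under any structure $S_0$, the following holds with probability at least $1-12/n$. The interval $[\hat L,\hat U]$ contains $\psi(S_0)$, and if $\delta_0\in\cD_0$, then $\hat L$, $\hat U$ and $\hat\psi$ differ from $\psi(S_0)$ by at most
\[
\omega(65t_n)+6\sqrt{t_n}+8t_n .
\]
\item[(ii)] Let $\omega_n=\omega(1/(16n))$. There are structures $S$ and $S_0$, with $\delta_0\in\cD_0$, such that every estimator errs by at least $\omega_n/4$ with probability at least $3/8$ under one of them. Every interval with coverage $1-\alpha$ under both has length at least $\omega_n/2$ with probability at least $3/4-2\alpha$ under $S_0$. These bounds hold even if $G$ is known.
\end{enumerate}
\end{theorem}

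\begin{remark}
Neither order can be improved in general. Theorem~\ref{thm:logit} attains the lower one. To see that the logarithm can be necessary, let $X_i$ be uniform on $[0,2\pi]$, $\cB=[-1,1]$, $\normm\delta\le1/4$, $\psi=\delta_1$, $\cD_0=\{0\}$, and let $Y_i$ be binary with
\[
f(1\mid x,b;\delta)=\tfrac12+\normm\delta^4+b(\delta_1\cos x+\delta_2\sin x).
\]
When $\normm\delta=\epsilon$, a choice of $b$ restores the probability $1/2$ except on two arcs of length of order $\epsilon^3$. Hence $\omega(t)\asymp t^{1/11}$. There are of order $\epsilon^{-3}$ such alternatives with $\delta_1\ge\epsilon/2$ and disjoint arcs. Their likelihood ratios are uncorrelated under $\delta=0$, so their equal mixture has chi-square divergence at most $C\epsilon^3\exp(Cn\epsilon^{11})$. This vanishes when $n\epsilon^{11}=c\log n$ with $c$ small. A uniformly valid interval therefore needs length of order $\omega(\log n/n)$ at $\delta=0$.
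\end{remark}

\subsection{Primitive Conditions for a Power Law}
A set or function is (globally) \emph{subanalytic} if it can be defined from polynomials and from analytic functions restricted to compact boxes, using equalities, inequalities, Boolean operations and quantifiers over real variables.

\begin{condition}\label{c:an}\leavevmode
\begin{enumerate}
\item $\cY$ is finite, and $\Pi$ consists of all laws on $\cB$. The sets $\mathcal X$, $\cB$, $\cD$, $\cD_0$ are compact and subanalytic. The functions $f$ and $m$ are continuous and subanalytic.
\item $G$ is the law of $\Gamma(\xi)$, where $\Gamma$ is subanalytic and $\xi$ is uniform on a bounded subanalytic set of positive volume.
\end{enumerate}
\end{condition}

\noindent
Part 1 holds when the sets are finite unions of boxes and $f,m$ are analytic near them. Part 2 allows analytic densities on boxes, discrete regressors, interactions, a mass of exact stayers, and densities proportional to $|d|^a$ with rational $a>-1$. When $\psi$ is a coordinate of $\delta$, the result below also holds after multiplying $G$ by any density that is bounded above and away from zero, since this changes $\cI$ by a bounded factor.

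\begin{theorem}\label{thm:power}
Suppose Conditions~\ref{c:reg} and~\ref{c:an} hold, $\omega(0)=0$, and $\omega(t)>0$ for $t>0$. Then there are a rational $\rho>0$ and a constant $C$ such that, for small $t$,
\[
t^\rho\log^{-C}(1/t)\le\omega(t)\le t^\rho\log^{C}(1/t).
\]
Moreover:
\begin{enumerate}
\item[(i)] $\rho\le1/2$ if $\psi(\delta_0,\pi)$ varies with $\pi$ for some $\delta_0\in\cD_0$, or if $\psi$ is a coordinate of $\delta$ and $\cD_0$ contains an interior point $\delta_0$ of $\cD$. Both bounds of Theorem~\ref{thm:main} then equal $n^{-\rho}$ up to powers of $\log n$.
\item[(ii)] In the second case of (i), suppose that for $G$-almost every $x$ no nonzero $g$ satisfies $\sum_yg(y)f(y\mid x,b;\delta_0)=0$ for all $b\in\cB$. Then $\rho<1/2$.
\end{enumerate}
\end{theorem}

\begin{remark}
Models that restrict only conditional means are covered when outcomes are bounded. Suppose $\E[Y_i\mid X_i=x]=\int\mu(x,b;\delta)\,\pi(db\mid x)$, with $|Y_{it}|\le B$ and $|\mu_t|\le B/2$. Draw a period $t$ uniformly, and then a sign that is positive with probability $(1+Y_{it}/B)/2$. The result follows (\ref{eq:model}) with probabilities $(1\pm\mu_t/B)/(2T)$, so the upper bounds apply. For the lower bounds, let the $Y_{it}\in\{-B,B\}$ be independent given $X_i$. In both experiments $\chi$ is comparable to the squared distance between mean vectors. Taking $\mu=Xb+W\delta$ gives the linear model for any $T$ and $p$.
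\end{remark}

\section{Application: logit and Poisson models with a random slope}\label{sec:app}
\subsection{Specification}
Given $(X_i,\beta_i)$, let the outcomes be independent over time, with index
\[
\eta_{it}=\beta_{i1}+\beta_{i2}z_{it}+w_{it}'\delta .
\]
In the logit, $Y_{it}$ is binary with log odds $\eta_{it}$. In the Poisson model it has mean $e^{\eta_{it}}$. Write $z_i=(z_{i1},\dots,z_{iT})'$, and let $W_i$ have rows $w_{it}'$.

\begin{condition}\label{c:design}\leavevmode
\begin{enumerate}
\item $\cB\subset\R^2$ and $\cD\subset\R^q$ are compact with nonempty interior, and $\Pi$ consists of all laws on $\cB$.
\item $X_i=(z_i,v_i)$ has a density, bounded above and away from zero, with respect to the product of Lebesgue measure on $[0,1]^T$ and a probability measure $\mu$ on a compact set.
\item $W_i=w(z_i,v_i)$ with $w$ continuous, and $\int_0^1\!\int w(s\iota,v)'Mw(s\iota,v)\,\mu(dv)\,ds$ is nonsingular.
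\end{enumerate}
\end{condition}

\noindent
Part 3 holds for the drifting coefficients of \cite{GP}, where $w_{it}'\delta=(1,z_{it})\delta_t$ and $\delta_1=0$. The variable $v_i$ allows further regressors with common coefficients.

\subsection{The logit}
Let $\cY_*=\{y\in\{0,1\}^T:|y|=\lfloor T/2\rfloor\}$ and $K=|\cY_*|-1$. For almost every $z$, the $K+1$ numbers $z'y$, $y\in\cY_*$, are distinct. Define
\begin{equation}\label{eq:weights}
c_y(z)=d(z)\prod_{\tilde y\in\cY_*\setminus\{y\}}\frac1{z'(y-\tilde y)},\qquad
\gamma(z)=\sum_{y\in\cY_*}c_y(z)\,y,
\end{equation}
where $d(z)>0$ is chosen so that $\sum_yc_y^2=1$. These are divided-difference weights, and they annihilate every polynomial in $z'y$ of degree below $K$. The number $d(z)$ takes the place of the determinant. For $T=2$ it is $|z_2-z_1|/\sqrt2$.

For a threshold $h_0\to0$, let $s_i=1$ if $Mz_i\in\mathcal W$ and $s_i=0$ otherwise, where
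\[
\mathcal W=\begin{cases}
\{z\perp\iota:\ \normm z^K\le h_0\},&T\ne3,\\
\{z\perp\iota:\ \normm z^4\le h_0,\ \min_t\prod_{u\ne t}|z_u-z_t|\le h_0\},&T=3.
\end{cases}
\]
The volume of $\mathcal W$ has order $\upsilon(h_0)$, where $\upsilon(h)=h^{(T-1)/K}$ for $T\ne3$ and $\upsilon(h)=h\log(1/h)$ for $T=3$.

Let $\check\delta$ minimize $\sum_is_i\I[Y_i\in\cY_*]\exp(-Y_i'MW_i\delta)$ over $\cD$. This is a convex criterion of the type used by \cite{VMLC}. Let $\hat\delta$ be the zero of $\sum_ig_i(\delta)$ in $\R^q$ nearest to $\check\delta$, or $\check\delta$ if there is none, where
\[
g_i(\delta)=s_i\,\I[Y_i\in\cY_*]\;W_i'\gamma(z_i)\;c_{Y_i}(z_i)\exp(-Y_i'MW_i\delta).
\]
Neither step uses $\cB$. Put $\hat J=\sum_i\partial g_i(\hat\delta)/\partial\delta'$ and $\hat V=\hat J^{-1}\sum_ig_i(\hat\delta)g_i(\hat\delta)'\hat J^{-1\prime}$.

\begin{theorem}\label{thm:logit}
Consider the logit with $T\ge2$ under Condition~\ref{c:design}. Let $r_n=n^{-K/(2K+T-1)}$ for $T\ne3$ and $r_n=(n\log n)^{-1/3}$ for $T=3$.
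\begin{enumerate}
\item[(i)] If $h_0\asymp r_n$, then $\hat\delta-\delta_0=O_p(r_n)$ uniformly over structures.
\item[(ii)] If $h_0=o(r_n)$ and $n\upsilon(h_0)\to\infty$, then $\hat V^{-1/2}(\hat\delta-\delta_0)\to_dN(0,I_q)$ uniformly over structures.
\item[(iii)] For each coordinate of $\delta$, and each $\cD_0$ containing an interior point of $\cD$, we have $\omega(1/(16n))\gtrsim r_n$. Hence $r_n$ is the minimax rate.
\end{enumerate}
\end{theorem}

\begin{remark}
For $T\ne3$ this is the rate of a local polynomial of degree $K-1$ in $T-1$ dimensions. In \cite{CJR} the polynomial is fitted across units, and its degree is limited by the assumed smoothness. Here it is fitted across the possible outcome paths of one unit, and the likelihood supplies the smoothness. The substance of (iii) is that no other near-coincidence among the subset sums of $z_i$ gives a better rate.
\end{remark}

\subsection{The Poisson model}
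Let $\lambda(t)=(\log(1/t))^{1/T}(\log\log(1/t))^{1-1/T}$.

\begin{theorem}\label{thm:poisson}
Consider the Poisson model with $T\ge3$ under Condition~\ref{c:design}. For each coordinate of $\delta$, each $\cD_0$ containing an interior point of $\cD$, and small $t$,
\[
\sqrt t\,e^{c\lambda(t)}\le\omega(t)\le\sqrt t\,e^{C\lambda(t)} .
\]
Hence the minimax rate is $n^{-1/2}\exp\{\Theta(\lambda(1/n))\}$, and the estimator of Section~\ref{sec:est} has a rate of this form.
\end{theorem}

\section{Conclusion}
When the information bound of a nonlinear panel model vanishes, the modulus (\ref{eq:omega}) takes over its role, and one procedure attains it up to a logarithm. With analytic likelihoods and finitely many outcomes, the modulus is a rational power up to logarithms. With a random slope, the power is governed by a central binomial coefficient in the logit, while count outcomes fall outside the power scale.

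The results have limits. The general estimator solves a large, though polynomial, number of convex programs, and we have not studied its numerical performance. For a partially identified target, Theorem~\ref{thm:main} gives valid intervals but does not recover the sharp identified set. The closed forms concern $\delta$ with one random slope. Exponents for several slopes, the constant in the Poisson rate, and the gain from smoothness of $x\mapsto\pi(\cdot\mid x)$ are not determined here.

\appendix
\section{Lemmas}
A function is \emph{constructible} if it is a finite sum of finite products of subanalytic functions and logarithms of positive subanalytic functions. The first lemma lists the published results that we use.

\begin{lemma}\label{lem:facts}\leavevmode
\begin{enumerate}
\item[(a)] \emph{\citep{vdDM}.} In a subanalytic family of subsets of $\R$, the number of connected components is bounded. As $t\downarrow0$, a subanalytic function of $t$ is either eventually zero or asymptotic to a nonzero multiple of a rational power of $t$.
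\item[(b)] \emph{\citep[Theorem 1.3]{CM11}.} If $v(\theta,\xi)$ is subanalytic and integrable in $\xi$ for every $\theta$, then $\int v\,d\xi$ is constructible.
\item[(c)] \emph{\citep[Theorem 1.5 and the comment after it]{CM13}.} Given finitely many subanalytic functions on a subanalytic set, the set has a finite partition with the following property. Each piece is the image, under an analytic bijection, of some $B=B'\times(0,1)^j$, with $B'$ a point or a bounded connected open set. In the coordinates $(v,z)\in B$, each function is either zero or of the form $\pm z^\gamma U(v,z)$, with $\gamma\in\mathbb Z^j$ and $U$ positive and analytic near the closure $\bar B$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:proxy}
If $v:\Theta\times[0,1]^k\to[0,1]$ is subanalytic, there is a subanalytic $v^*:\Theta\to[0,1]$ with $v^*\le\int v\,d\xi\le Cv^*(1+\log(1/v^*))^k$. The right side is read as zero when $v^*=0$.
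\end{lemma}

\begin{lemma}\label{lem:exponent}
Let $F$ be bounded and constructible, and let $e\ge0$ be bounded and subanalytic, on a common domain. Put $w(t)=\sup\{|F|:e\le t\}$, with $\sup\emptyset=0$, and suppose $w(t)\to0$ as $t\downarrow0$. Then either $w=0$ near zero, or $t^\rho\lesssim w(t)\lesssim t^\rho\log^C(1/t)$ near zero for some rational $\rho>0$.
\end{lemma}

The last two lemmas concern Section~\ref{sec:app} and assume Condition~\ref{c:design}. In both models
\begin{equation}\label{eq:expfam}
f(y\mid x,b;\delta)=\frac{\exp(y'W\delta+b_1|y|+b_2z'y)}{y!\,A(x,b;\delta)},\qquad y!=\prod_ty_t!,
\end{equation}
with $A$ bounded above and away from zero. Writing $\epsilon=\normm{\delta-\delta_0}$, we have
\begin{equation}\label{eq:bounds}
C^{-|y|-1}\le y!\,f\le C^{|y|+1},\qquad
y!\,|f(y\mid x,b;\delta)-f(y\mid x,b;\delta_0)|\le\epsilon\,C^{|y|+1},\qquad
\sum_{|y|=j}\frac1{y!}\le\frac{T^j}{j!}.
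\end{equation}
In particular Condition~\ref{c:reg} holds for a rescaled coordinate of $\delta$, and changing $\delta_0$ to $\delta$ with the same mixing law gives $\chi\lesssim\epsilon^2$. A \emph{slice} is the set of outcomes with a given value of $|y|$. Define
\[
d_k(z)=\min_{|y|\le k}\ \prod_{\tilde y\ne y,\ |\tilde y|=|y|}|z'(y-\tilde y)| .
\]

\begin{lemma}\label{lem:match}
Let $\pi_0$ be the uniform density on a fixed square in $\cB$, and let $P_0$, $P_1$ be the outcome probabilities under $(\delta_0,\pi_0)$, $(\delta,\pi_0)$. Let $k,N\le J$ be positive integers such that each slice with $|y|\le k$ has at most $N$ elements. Whenever $d_k(z)>0$, there is a function $\zeta(b)$ supported on the square, depending measurably on $x$, such that
\[
\sup|\zeta|\le\frac{\epsilon\,C^J(CJ)^N}{d_k(z)},\qquad
\int f(y\mid x,b;\delta)(\pi_0+\zeta)(b)\,db=\begin{cases}P_0(y\mid x),&|y|\le k,\\P_1(y\mid x),&k<|y|\le J.\end{cases}
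\]
\end{lemma}

\begin{lemma}\label{lem:small}
In the logit, $\Pr(d_T(z_i)\le h)\lesssim\upsilon(h)$ as $h\downarrow0$.
\end{lemma}

\noindent
Lemma~\ref{lem:small} is related to the formula for the singularity exponent of a hyperplane arrangement \citep{Mus} and to the counting problem of \cite{AAK}. We prove directly what is needed.

\begin{proof}[Proof of Lemma~\ref{lem:proxy}]
Let $v_1=\sup_I|I|\inf_{\xi_1\in I}v$, where $I$ ranges over open subintervals of $[0,1]$. This function of $(\theta,\xi_2,\dots,\xi_k)$ is subanalytic, and $v_1\le\int v\,d\xi_1$. By Lemma~\ref{lem:facts}(a), the set $\{\xi_1:v>s\}$ has at most $C$ components. Each has length at most $\min(1,v_1/s)$. Integrating over $s\in(0,1)$ gives $\int v\,d\xi_1\le C\Phi(v_1)$, where $\Phi(s)=s(1+\log(1/s))$. Since $\Phi$ is concave, integration over the other coordinates yields $\int v_1\le\int v\le C\Phi(\int v_1)$. Induction on $k$, applied to $v_1$, finishes the proof.
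\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exponent}]
Apply Lemma~\ref{lem:facts}(c) to $e$ and to the subanalytic functions from which $F$ is built. It suffices to treat one piece. There
\[
F=\sum_sa_s(v,z)\prod_{i\le j}(\log z_i)^{s_i},
\]
where the sum is finite and each $a_s$ is a function analytic near $\bar B$ divided by a monomial in $z$. Discard the piece if $F=0$ on it, as must happen if $e=0$ on it. Otherwise $e\asymp z^\gamma$, and $\gamma\ge0$ because $e$ is bounded. If $\gamma=0$, the piece does not affect $w(t)$ for small $t$, so assume $\gamma\ne0$.

Let $o_i$ be the least order in $z_i$ among the nonzero $a_s$, and let $l_i$ be the largest $s_i$ among the terms of that order. As $z_i\downarrow0$ with the other variables fixed,
\begin{equation}\label{eq:leading}
F=z_i^{o_i}(\log z_i)^{l_i}\,(F_i+o(1)).
\end{equation}
Here $F_i$ is an expression of the same form in the other variables, and at least one of its coefficients is nonzero. Induction on $j$, using (\ref{eq:leading}), shows that such an expression is not identically zero. Fix the other variables at a point where $F_i\ne0$.

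Boundedness of $F$ now forces $o_i\ge0$, with $l_i=0$ when $o_i=0$. If $\gamma_i>0$, then (\ref{eq:leading}) gives $w(t)\gtrsim t^{o_i/\gamma_i}$, and hence $o_i>0$. Put $\rho=\min\{o_i/\gamma_i:\gamma_i>0\}$. The lower bound follows.

By Taylor's formula in each coordinate, $|a_s|\lesssim z^o$, with an additional factor $z_i$ for every $i$ such that $o_i=0<s_i$. These factors absorb the corresponding logarithms, so $|F|\lesssim z^o(1+\log(1/z^o))^C$. Since $z^o\le(z^\gamma)^\rho$, the upper bound follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:match}]
We use a standard cutoff construction \citep[Section 1.3]{Hor}. Convolve a fixed smooth density of small support with $J$ uniform densities on intervals of length $c/J$. For $j\le J$, the $j$th derivative of the result is bounded by $C(CJ)^j$, as one sees by placing the derivatives on $j$ different uniform factors. Let $\kappa(b)$ be a product of two such densities, supported in the square, and let $\hat\kappa(s)=\int e^{b's}\kappa(b)\,db>0$.

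For a polynomial $Q(s_1,s_2)$, set $\zeta=A(x,b;\delta)\,Q(-\partial_b)\kappa$. With $s_y=(|y|,z'y)'$, equation (\ref{eq:expfam}) and integration by parts give
\[
\int f(y\mid x,b;\delta)\,\zeta(b)\,db=e^{y'W\delta}\,\hat\kappa(s_y)\,Q(s_y)/y!\,.
\]
So we need $Q(s_y)=a_y:=y!\,(P_0-P_1)(y\mid x)\,e^{-y'W\delta}/\hat\kappa(s_y)$ for $|y|\le k$, and $Q(s_y)=0$ for $k<|y|\le J$. Take
\[
Q(s)=\sum_{|y|\le k}a_y\prod_{0\le j\le J,\ j\ne|y|}\frac{s_1-j}{|y|-j}\ \prod_{\tilde y\ne y,\ |\tilde y|=|y|}\frac{s_2-z'\tilde y}{z'(y-\tilde y)} .
\]
There are at most $(J+1)J$ terms, and $|a_y|\le\epsilon C^J$ by (\ref{eq:bounds}). Each derivative of $\kappa$ costs a factor $CJ$. The first product therefore contributes at most $(CJ)^J/(|y|!\,(J-|y|)!)\le(2CJ)^J/J!$, which is at most exponential in $J$. The second contributes at most $(CJ)^N/d_k(z)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:small}]
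For $T=2$ the nonempty products equal $|z_1-z_2|$. For $T=3$ they have the form $|z_s-z_t||z_u-z_t|$. The claim is immediate in these cases. Let $T\ge4$, $D=T-1$, $N=K+1$ and $\varrho=K/D$.

\textbf{Step 1 (Counting).} We show that if a subset $F$ of a slice lies in an affine subspace of dimension $j$, with $1\le j<D$, then
\begin{equation}\label{eq:count}
|F|-1<\varrho j .
\end{equation}
Suppose first that $j\ge3D/4$, and let the slice be $|y|=l$. Since $j<D$, some linear form $a'y$ with $a_s\ne a_t$, for some $s,t$, is constant on $F$. Two paths that differ by swapping unequal entries $s$ and $t$ cannot both lie in $F$. Hence
\[
|F|\le\binom{T-2}{l-2}+\binom{T-2}{l-1}+\binom{T-2}{l}.
\]
The right side is symmetric about $l=T/2$, and its increment $\binom{T-2}{l+1}-\binom{T-2}{l-2}$ is nonnegative for $l\le(T-1)/2$. It is thus largest at $l=\lfloor T/2\rfloor$, where it equals $N\{1-l(T-l)/(T(T-1))\}<3N/4$. So $|F|-1<3K/4\le\varrho j$.

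Now suppose $j<3D/4$. Some $j$ coordinates determine a point of the subspace, so $|F|\le2^j$. For $T=4,5$ we have $j\le2$ and $(2^j-1)/j\le3/2$, while $\varrho$ equals $5/3$ and $9/4$. For $T\ge6$ we have $N\ge\frac43\,2^{3D/4}$: this holds at $T=6,7$, and $N$ at least triples when $T$ increases by two. Since $(2^j-1)/j$ is increasing, it is less than $(2^{3D/4}-1)/(3D/4)<K/D$. This proves (\ref{eq:count}). There are finitely many cases, so $|F|-1\le\varrho'j$ for some fixed $\varrho'<\varrho$.

\textbf{Step 2 (Volume).} Fix $y\notin\{0,\iota\}$. There are at most $K$ vectors $y-\tilde y$ with $\tilde y\ne y$ in its slice, and they span $\iota^\perp$. Given $z$, choose a basis from them greedily, each time taking the vector outside the current span with the smallest $|z'(y-\tilde y)|$. Let $\ell_1,\dots,\ell_D$ be the corresponding values of $z'(y-\tilde y)$, so that $|\ell_1|\le\dots\le|\ell_D|\le T$.

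Let $n_j$ count the vectors in the span of the first $j$ basis vectors, with $n_0=0$. Then $n_j\le\varrho'j$ for $j<D$, and $n_D\le K$. Therefore
\[
\prod_{\tilde y}|z'(y-\tilde y)|\ \ge\ \prod_j|\ell_j|^{n_j-n_{j-1}}
=|\ell_D|^{n_D}\prod_{j<D}\Big|\frac{\ell_j}{\ell_{j+1}}\Big|^{n_j}
\ \gtrsim\ |\ell_D|^K\prod_{j<D}\Big|\frac{\ell_j}{\ell_D}\Big|^{\varrho'} .
\]
For each of the finitely many possible bases, change variables to $\ell_D$ and $u_j=\ell_j/\ell_D\in[-1,1]$. The Jacobian is proportional to $|\ell_D|^{D-1}$. After integrating out $\ell_D$, the set where the product is at most $h$ has volume at most
\[
Ch^{D/K}\int_{[-1,1]^{D-1}}\prod_j|u_j|^{-\varrho'/\varrho}\,du\lesssim h^{D/K}.
\]
Sum over $y$ and use the bounded density of $z_i$.
\end{proof}

\section{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $P_0,\tau_0,\psi_0$ for the quantities under $S_0$. Let $\bar\delta\in\cD_n$ be nearest to $\delta_0$. Replacing $\delta_0$ by $\bar\delta$, with the same mixing law, changes the density in $L^1$ and the conditional mean of $m$ by at most $1/n$ in total. Note that $nt_n\ge4$.

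\textbf{Step 1 (First-order conditions).} The partial derivatives of $(P-\tilde P)^2/(P+\tilde P)$ are $2g-g^2$ and $-2g-g^2$. They are bounded by $3$, so we may differentiate (\ref{eq:program}) along segments in $\Pi$. Let $(P^\circ,\tau^\circ)$ and $(\tilde P^\circ,\tilde\tau^\circ)$ be generated by any law in $\Pi$ under $\delta$ and $\tilde\delta$. Optimality gives
\begin{align*}
\tau^\circ-r\!\int(g-\tfrac12g^2)P^\circ&\le\tau-r\!\int(g-\tfrac12g^2)P,\\
-\tilde\tau^\circ+r\!\int(g+\tfrac12g^2)\tilde P^\circ&\le-\tilde\tau+r\!\int(g+\tfrac12g^2)\tilde P .
\end{align*}
The right sides add up to $\Psi$. Apply these inequalities to the true mixing law, and then replace $\bar\delta$ by $\delta_0$ at a cost of at most $3r/(2n)\le rt_n$. With $v(x)=\E[g^2\mid X_i=x]$ we obtain
\begin{align}
\E[\phi\mid X_i]&\ge\tau_0+\tfrac r2v-rt_n&&\text{if }\delta=\bar\delta,\label{eq:over}\\
\E[\phi\mid X_i]&\le\tau_0+\Psi-\tfrac r2v+rt_n&&\text{if }\tilde\delta=\bar\delta.\label{eq:under}
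\end{align}

\textbf{Step 2 (Concentration).} Regard $\Delta=\tau-\tilde\tau\in[-2,2]$ and $\chi\in[0,2]$, evaluated at the maximizer, as functions of $X_i$. Each of the following six inequalities fails with probability at most $e^{-nt_n}$:
\begin{align*}
\pm\E_n(g-\E[g\mid X_i])&\le\tfrac12\E_nv+2t_n,&\pm(\E_n\tau_0-\psi_0)&\le\sqrt{2t_n},\\
\E_n\chi&\ge\tfrac12\E\chi-2t_n,&\E_n\Delta&\le\E\Delta+2\sqrt{2t_n}.
\end{align*}
The right column is Hoeffding's inequality. The left column follows from Markov's inequality and the bounds $\E[e^{\pm g/2}\mid X_i]\le\exp(\pm\E[g\mid X_i]/2+v/4)$ and $\E e^{-\chi/2}\le e^{-\E\chi/4}$. By the definition of $t_n$, with probability at least $1-12/n$ all the inequalities hold for every triple $(\delta,\tilde\delta,r)$ and for both $m$ and $-m$. We work on this event. By symmetry it suffices to treat $\hat U$.

\textbf{Step 3 (Coverage).} Take $\delta=\bar\delta$ in (\ref{eq:U}). By (\ref{eq:over}) and Step 2, $\E_n\phi+3rt_n\ge\E_n\tau_0$ for every $(\tilde\delta,r)$. Hence $\hat U\ge\psi_0$.

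\textbf{Step 4 (Accuracy).} Fix $\delta\in\cD_n$ and take $\tilde\delta=\bar\delta$. By (\ref{eq:under}) and Step 2,
\[
\E_n\phi+3rt_n\le\psi_0+3\sqrt{2t_n}+B(r),\qquad B(r)=\E\Delta-\tfrac r4\E\chi+7rt_n .
\]
Let $V(s)$ be the supremum of $\psi(\delta,\pi)-\psi(\bar\delta,\tilde\pi)$ over pairs of structures of this form with $\cI\le s$, where $\sup\emptyset=-\infty$. Since $\cI$ is convex in $(\pi,\tilde\pi)$, $V$ is concave and nondecreasing. Its finite values lie in $[-2,2]$, and $\E\Delta\le V(\E\chi)$.

If $V(32t_n)=-\infty$, then $\E\chi>32t_n$. The largest $r\in\mathcal R_n$ is at least $n/2$ and gives $B(r)\le2-rt_n\le0$.

Otherwise $V$ has a supergradient $\sigma$ at $64t_n$, with $0\le\sigma\le4/(32t_n)$. Let $r$ be the smallest element of $\mathcal R_n$ with $r\ge4\sigma$. It exists because $4\sigma\le n/8$, and it satisfies $r\le8\sigma+1$. Then
\[
B(r)\le V(64t_n)+\sigma(\E\chi-64t_n)-\tfrac r4\E\chi+7rt_n\le V(64t_n)+7t_n .
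\]
Replacing $\bar\delta$ by $\delta_0$ changes $\cI$ by at most $3/n\le t_n$ and $\psi$ by at most $t_n$. So $V(64t_n)\le\omega(65t_n)+t_n$ when $\delta_0\in\cD_0$.

In both cases $\min_rB(r)\le\omega(65t_n)+8t_n$. Since $\delta$ was arbitrary, $\hat U\le\psi_0+\omega(65t_n)+4\sqrt{2t_n}+8t_n$. This proves (i).

\textbf{Step 5 (Lower bound).} Choose $S,S_0$ with $\delta_0\in\cD_0$, $\cI\le1/(16n)$ and $|\psi(S)-\psi(S_0)|\ge\omega_n/2$. The total variation distance between the two laws of the sample is at most their Hellinger distance, which is at most $\sqrt{n\cI}\le1/4$. The events that an estimator is closer than $\omega_n/4$ to $\psi(S)$ and to $\psi(S_0)$ are disjoint, so the two error probabilities add to at least $3/4$. An interval that is valid under both structures contains both values with $S_0$-probability at least $1-2\alpha-1/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
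\textbf{Step 1 (Reduction).} The probabilities are bounded away from zero, so $\chi(P,\tilde P)\asymp\normm{P-\tilde P}^2$. Replacing $\chi$ by this squared distance changes $\omega$ only by constant factors in its argument, and we do so.

Let $\theta=(\delta,\tilde\delta,s)\in\cD\times\cD_0\times\{-1,1\}$. Let $\mathcal K(x,\theta)$ be the set of attainable pairs $(u,\Delta)=(P-\tilde P,\,s(\tau-\tilde\tau))$. These sets are compact and convex, and by Carath\'eodory's theorem they form a subanalytic family. Their measurable selections are exactly the functions generated by pairs of structures \citep[Theorem 18.17]{AB}. So $\omega(t)$ is the supremum of $\E\Delta$ over $\theta$ and over selections with $\E\normm u^2\le t$.

We claim that $\omega(t)\to0$. Otherwise there are $\theta_k\to\theta$ and selections with $\E\normm{u_k}^2\to0$ and $\E\Delta_k\to c>0$. By the Lipschitz condition we may take $\theta_k=\theta$. The selections of $\mathcal K(\cdot,\theta)$ form a closed, bounded, convex subset of $L^2(G)$, which is weakly compact. A weak limit has $u=0$ and $\E\Delta=c$, contrary to $\omega(0)=0$.

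\textbf{Step 2 (A finite-dimensional supremum).} For $r>0$, let $(u_r,\Delta_r)$ maximize $\Delta-\frac r2\normm u^2$ over $\mathcal K(x,\theta)$. The maximizer is unique, so it is subanalytic in $(x,\theta,r)$ and continuous in $r$. Put $F(\theta,r)=\E\Delta_r$ and $e(\theta,r)=\E\normm{u_r}^2$. Any selection with $\E\normm u^2\le t$ satisfies
\[
\E\Delta\le F(\theta,r)+\tfrac r2\,(t-e(\theta,r))\qquad\text{for all }r>0 .
\]
This implies $e(\theta,r)\le t+8/r$. By continuity, either $e(\theta,r)=2t$ for some $r$, or $e(\theta,r)<2t$ for all $r$. Use that $r$ in the first case, and let $r\downarrow0$ in the second. We obtain
\[
\omega(t)\le\sup\{|F(\theta,r)|:e(\theta,r)\le2t\}\le\omega(2t).
\]

\textbf{Step 3 (The exponent).} By Condition~\ref{c:an}, $F$ and $e$ are constant multiples of integrals of bounded subanalytic functions over a cube. Lemma~\ref{lem:facts}(b) shows that $F$ is constructible. Lemma~\ref{lem:proxy} gives a subanalytic $e^*$ with $e^*\lesssim e\lesssim e^*(1+\log(1/e^*))^k$. With $w(t)=\sup\{|F|:e^*\le t\}$, Step 2 yields
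\[
w\big(ct/\log^k(1/t)\big)\le\omega(t)\le w(Ct)
\]
for small $t$. Thus $w$ is positive and tends to zero, and Lemma~\ref{lem:exponent} gives the stated bounds.

\textbf{Step 4 (Parts (i) and (ii)).} Mix two kernels that give different values of $\psi$ with weights $1-\epsilon$ and $\epsilon$, or move the relevant coordinate of $\delta_0$ by $\epsilon$. Either change moves $\psi$ by $c\epsilon$ at squared distance $O(\epsilon^2)$. Hence $\omega(t)\gtrsim\sqrt t$, which proves (i).

For (ii), let $\delta_\epsilon$ be $\delta_0$ with that coordinate moved by $\epsilon$. Let $v(\epsilon,x)\lesssim\epsilon^2$ be the squared distance between the sets of probability vectors attainable at $\delta_\epsilon$ and at $\delta_0$. For almost every $x$, there are $b_1,\dots,b_{|\cY|}$ whose probability vectors at $\delta_0$ form a basis. For small $\epsilon$, their average is a positive combination of the corresponding vectors at $\delta_\epsilon$, and the weights necessarily sum to one. So $v(\epsilon,x)=0$ for small $\epsilon$.

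Dominated convergence gives $\E v(\epsilon,X_i)=o(\epsilon^2)$. The subanalytic minorant from Lemma~\ref{lem:proxy} is then $o(\epsilon^2)$, and hence $O(\epsilon^{2+2a})$ for some $a>0$ by Lemma~\ref{lem:facts}(a). It follows that $\E v=O(\epsilon^{2+a})$ and $\omega(t)\gtrsim t^{1/(2+a)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:logit}]
Let $\varpi=\Pr(s_i=1)\asymp\upsilon(h_0)$. Note that $nr_n^2\upsilon(r_n)\asymp1$, and that $n\varpi\to\infty$ in (i) and (ii). Steps 1--4 hold along any sequence of structures, which gives uniformity.

\textbf{Step 1 (Bias).} Put $\tilde z=Mz$. Since $|y|$ is constant on $\cY_*$, (\ref{eq:expfam}) gives
\[
P_{S_0}(y\mid x)=\exp(y'MW\delta_0)\,\varphi_x(\tilde z'y),\qquad y\in\cY_*,
\]
where $\varphi_x(u)$ is the integral of $e^{b_2u}$ against a measure on $\cB$ whose mass is bounded above and away from zero. Each derivative of $\varphi_x$ is bounded on bounded sets, uniformly in $x$ and $S_0$. Thus
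\begin{equation}\label{eq:gmean}
\E[g_i(\delta)\mid X_i=x]=s_i\,W'\gamma\sum_{y\in\cY_*}c_y\,\varphi_x(\tilde z'y)\exp\{y'MW(\delta_0-\delta)\}.
\end{equation}
At $\delta_0$ the sum is $d(z)$ times a $K$th divided difference of $\varphi_x$, and so is $O(d(z))$. By (\ref{eq:weights}), $d(z)\le\min_y\prod_{\tilde y}|z'(y-\tilde y)|\lesssim h_0$ on $\mathcal W$. Hence $\E g_i(\delta_0)=O(\varpi h_0)$.

\textbf{Step 2 (Signal).} Since $\sum_yc_y=0$, we have $\gamma\perp\iota$. The map $\gamma$ commutes with permutations of the periods, and $\mathcal W$ is invariant under them. The average of $\gamma\gamma'$ over $\mathcal W$ therefore equals $aM$ for a scalar $a$.

For $T=3$, $\normm\gamma=1$ and $a=1/2$. For $T\ne3$, $a$ does not depend on $h_0$, by homogeneity. To see that $a>0$, take $y,\tilde y\in\cY_*$ with disjoint supports. No other pair in $\cY_*$ has a difference parallel to $y-\tilde y$. At a generic point of the hyperplane $z'(y-\tilde y)=0$, only these two nodes coincide. As $z$ approaches such a point, the weights concentrate on the pair and $\normm\gamma\to\normm{y-\tilde y}/\sqrt2>0$.

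The set $\mathcal W$ shrinks to the origin, so $w(z,v)=w(\bar z\iota,v)+o(1)$ uniformly when $Mz\in\mathcal W$, where $\bar z=\iota'z/T$. Integrating first over $\mathcal W$ and then over $(\bar z,v)$, Condition~\ref{c:design} gives, for large $n$,
\begin{equation}\label{eq:signal}
\E[s_iW_i'\gamma\gamma'W_i]\succeq c\,\varpi I_q .
\end{equation}

\textbf{Step 3 (Preliminary estimator).} Divide the criterion for $\check\delta$ by $n\varpi$. Its variance is $O(1/(n\varpi))$ and its Lipschitz constant on $\cD$ is $O_p(1)$. It is therefore uniformly within $o_p(1)$ of
\[
\varpi^{-1}\E\Big[s_i\,\varphi_{X_i}(0)\sum_{y\in\cY_*}\exp\{y'MW_i(\delta_0-\delta)\}\Big].
\]
By symmetry, $\sum_yMy=0$ and $\sum_yMyy'M$ is a positive multiple of $M$. So this function has zero gradient at $\delta_0$. Its Hessian is bounded below on bounded sets, by (\ref{eq:signal}) and $\gamma\gamma'\preceq CM$. Hence $\check\delta-\delta_0=o_p(1)$.

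\textbf{Step 4 (Parts (i) and (ii)).} Let $\bar g=(n\varpi)^{-1}\sum_ig_i$. On bounded sets, $g_i$ and its first two derivatives are bounded by $Cs_i$. Step 1 and (\ref{eq:gmean}) give
\[
\bar g(\delta_0)=O_p\big(h_0+(n\varpi)^{-1/2}\big),\qquad
\frac{\partial\bar g(\delta_0)}{\partial\delta'}=-J_n+o_p(1),\qquad
J_n=\varpi^{-1}\E[s_i\varphi_{X_i}(0)W_i'\gamma\gamma'W_i]\succeq cI_q .
\]
The second derivatives of $\bar g$ near $\delta_0$ are bounded by a constant with probability tending to one. By the inverse function theorem, with probability tending to one $\bar g$ has exactly one zero in a ball of fixed radius about $\delta_0$, and this zero is at distance $O(\normm{\bar g(\delta_0)})$. By Step 3 it is $\hat\delta$. So $\hat\delta-\delta_0=(J_n^{-1}+o_p(1))\,\bar g(\delta_0)$, which proves (i).

Since $\sum_yc_y^2=1$ and the outcome probabilities are bounded below, (\ref{eq:signal}) shows that $\Omega_n=\varpi^{-1}\E[g_i(\delta_0)g_i(\delta_0)']$ has eigenvalues bounded above and away from zero. Under (ii), $h_0\sqrt{n\varpi}\to0$. The summands are bounded and $n\varpi\to\infty$, so the Lindeberg--Feller theorem gives $\sqrt{n\varpi}\,\Omega_n^{-1/2}\bar g(\delta_0)\to_dN(0,I_q)$. Chebyshev's inequality and consistency give $n\varpi\hat V=J_n^{-1}\Omega_nJ_n^{-1}+o_p(1)$. This proves (ii).

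\textbf{Step 5 (Part (iii)).} Move one coordinate of an interior $\delta_0\in\cD_0$ by $\epsilon$. Apply Lemma~\ref{lem:match} with $k=T$, $N=K+1$ and $J=\max(T,N)$. If $d_T(z)\ge C\epsilon$ for a large enough $C$, then $\pi_0+\zeta\ge0$. It reproduces $P_0$ at every outcome, and so has mass one. Use it as the mixing law for these $x$, and keep $\pi_0$ for the others. By Lemma~\ref{lem:small},
\[
\cI\lesssim\epsilon^2\Pr(d_T(z_i)<C\epsilon)\lesssim\epsilon^2\upsilon(\epsilon).
\]
This is at most $1/(16n)$ for $\epsilon=cr_n$ with $c$ small. Theorem~\ref{thm:main}(ii) gives the minimax statement.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poisson}]
\textbf{Step 1 (Lower bound).} Move one coordinate of an interior $\delta_0\in\cD_0$ by a small $\epsilon$. With $L=\log(1/\epsilon)$, set
\[
k=\lfloor(L/\log L)^{1/T}\rfloor,\qquad h=k^{-k},\qquad N=(k+1)^{T-1},\qquad J=\lceil3L/\log L\rceil .
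\]
Outside a set of probability at most $C(2k+1)^Th$, every factor in the definition of $d_k(z)$ is at least $h$, so $d_k(z)\ge h^N$. Since $N\log(CJ/h)=(1+o(1))L/T$ and $J=o(L)$, Lemma~\ref{lem:match} gives $\sup|\zeta|\le\epsilon^{1-1/T+o(1)}$. Thus $0\le\pi_0+\zeta\le2\pi_0$.

Let $\bar P=\int f(\cdot\mid x,b;\delta)(\pi_0+\zeta)\,db$. Splitting the outcomes at $|y|=k$ and $|y|=J$, and using (\ref{eq:bounds}),
\[
\sum_y\big(\bar P^{1/2}-P_0^{1/2}\big)^2\le\epsilon^2\,\frac{C^k}{k!}+\frac{C^J}{J!},\qquad\frac{C^J}{J!}=\epsilon^{3+o(1)} .
\]
Normalizing $\pi_0+\zeta$ to have mass one projects $\bar P^{1/2}$ onto the unit sphere, which at most doubles its distance from $P_0^{1/2}$. Use this mixing law, and keep $\pi_0$ on the exceptional set. Then
\[
\cI\le\epsilon^2\exp\{-(1+o(1))\,k\log k\}\le\epsilon^2e^{-c\lambda(\epsilon)} .
\]
Taking $\epsilon=\sqrt t\,e^{c'\lambda(t)}$ with $c'$ small proves the lower bound.

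\textbf{Step 2 (An informative set of units).} Now let $t$ be small, and let $S,S_0$ be any structures with $\epsilon=\normm{\delta-\delta_0}\ge\sqrt t$. With $L=\log(1/t)$, redefine
\[
k=\lceil(TL/\log L)^{1/T}\rceil,\qquad h=k^{-k},\qquad N=k^{T-1}.
\]
Put $\Delta=W(\delta-\delta_0)$, so that $\normm\Delta\le C\epsilon$. By the rank condition, and the boundedness and uniform continuity of $w$, there are two periods, labelled $1$ and $2$, and a set of $(\bar z,v)$ of measure at least $c$ with the following property: $\bar z\in[c,1-c]$, and $|\Delta_1-\Delta_2|\ge c\epsilon$ whenever $\normm{Mz}\le c$. The constant does not depend on the structures. For such $(\bar z,v)$ consider
\[
z=\bar z\iota+hM(z^0+\xi),\qquad z^0=(1,0,k,k^2,\dots,k^{T-2})',\qquad\xi\perp\iota,\quad\max_j|\xi_j|\le k^{-3}.
\]
These regressor values have probability at least $c(hk^{-3})^{T-1}\ge k^{-Ck}$. Fix one, and write $u_y=(z^0+\xi)'y$.

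\textbf{Step 3 (No polynomial reproduces the shift).} Consider the $N$ outcomes with $|y|=Tk$, $0\le y_1<k$, and $1\le y_j\le k$ for $j\ge3$. They have $y_2>k$, so $y+a$ is also an outcome in this slice, where $a=(k,1-k,-1,0,\dots,0)'$. The $N$ integers $z^{0\prime}y$ are distinct, and $z^{0\prime}a=0$. For large $k$ the nodes $u_y,u_{y+a}$ therefore form $N$ pairs of width at most $2k^{-2}$, separated by gaps of at least $1/2$.

Suppose that a polynomial $Q$ of degree below $N$ satisfies $|Q(u_y)-y'\Delta|\le\epsilon$ at all $2N$ outcomes. Since $|a'\Delta|\ge ck\epsilon$, the two nodes of each pair are distinct, and $|Q'|\ge ck^3\epsilon$ somewhere between them. Since $|y'\Delta|\le Ck\epsilon$, we also have $|Q'|\le Ck\epsilon$ somewhere in each gap. Then $(Q')^2-k^4\epsilon^2$ changes sign at least $2N-2$ times, although its degree is at most $2N-4$. So no such $Q$ exists.

\textbf{Step 4 (Upper bound).} On the slice $|y|=Tk$, (\ref{eq:expfam}) gives
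\[
\log\frac{P_S(y\mid x)}{P_{S_0}(y\mid x)}=y'\Delta+\text{constant}+F_S(hu_y)-F_{S_0}(hu_y),
\]
where $F_S$ and $F_{S_0}$ are cumulant generating functions of $b_2$ under probability measures on $\cB$. Both are analytic and bounded by one on a complex disc whose radius depends only on $\cB$. Since $|u_y|\le Ck^{T-1}$, replacing them by their Taylor polynomials of degree $N-1$ causes an error of at most
\[
4(Chk^{T-1})^N=\exp\{-(1+o(1))\,k^T\log k\}=t^{1+o(1)}\le\epsilon/2 .
\]
By Step 3, the absolute log ratio exceeds $\epsilon/2$ at some outcome in the slice. That outcome has probability at least $k^{-Ck}$, by (\ref{eq:bounds}). Since $(P-\tilde P)^2/(P+\tilde P)=(P+\tilde P)\tanh^2(\frac12\log(P/\tilde P))$, we have $\chi\ge\epsilon^2k^{-Ck}$ on the set of Step 2. Hence
\[
\cI(S,S_0)\ge\epsilon^2k^{-Ck}\ge\epsilon^2e^{-C\lambda(t)} .
\]
So $\cI\le t$ implies $\epsilon\le\sqrt t\,e^{C\lambda(t)}$, which is the upper bound. The statement on rates follows from Theorem~\ref{thm:main}, because $\log\log n=o(\lambda(1/n))$.
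\end{proof}

\end{document}
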